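# Almost global stability of Kirchhoff's elliptical vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kirchhoff ellipses are almost globally stable solutions of the 2d Euler equations in $\mathbb R^2$. Fix any $N$ and any aspect ratio in Love's range $(1,3)$, outside a set of Hausdorff dimension zero. Then every perturbation of the boundary which has size $\varepsilon$ in a sufficiently wide complex strip remains of size $O(\varepsilon)$ in an analytic norm, up to rigid motions, for times $\varepsilon^{-N}$. The zero frequency of the ellipse is removed by the reduction of the angular momentum of Berti, Hassainia and Masmoudi. The other frequencies form an arithmetic progression up to exponentially small corrections, so the small divisors are exponentially small. We compensate for them by showing that, near an ellipse, contour dynamics is an ordinary differential equation on functions analytic in a strip of *arbitrary* width.

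## 1. Introduction and main result

A linearly stable vortex may still lose its shape after a long time, because weak nonlinear effects accumulate and its boundary can shed thin filaments. In this paper we show that, for the Kirchhoff ellipses and a large class of analytic perturbations, this does not happen on any polynomial time scale.

We consider the Euler equations in the plane,
$$\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \Delta\psi=\omega .\tag{1.1}$$
By Yudovich's theorem [Y], a datum $\mathbf 1_{D(0)}$ generates a unique global solution $\mathbf 1_{D(t)}$, called a vortex patch. A smooth boundary stays smooth [Ch, BC], but the general bounds on its curvature grow like a double exponential in time.

We identify $\mathbb R^2$ with $\mathbb C$. The ellipse of area $\pi$ and aspect ratio $\gamma>1$ is bounded by
$$w(\theta):=\gamma^{\frac12}\cos\theta+i\gamma^{-\frac12}\sin\theta=r\,(e^{i\theta}+\kappa e^{-i\theta}),\qquad \kappa:=\frac{\gamma-1}{\gamma+1},\quad r:=(1-\kappa^2)^{-\frac12}.$$
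Kirchhoff [K] found that it rotates rigidly with angular velocity $\Omega:=(1-\kappa^2)/4$. Love [L] showed that it is linearly stable for $\gamma<3$ and unstable for $\gamma>3$. In the second case it is also nonlinearly unstable [GHS].

For $\gamma<3$, the energy method of Wan [W] and Tang [T] controls the area of the symmetric difference with an ellipse, under a condition on the support of the solution (see the discussion in [CJ]). It gives no control of the slope, curvature or length of the boundary. Berti, Hassainia and Masmoudi [BHM] constructed special quasi-periodic patches which stay close to the ellipse forever. This leaves the question of how long an *arbitrary* small perturbation keeps its shape. To our knowledge, no bound beyond the time scale $\varepsilon^{-1}$ was available. A simple form of our result is the following.

**Theorem 1.1 (Almost global stability).** *Let $\gamma\in(1,3)$ lie outside a set of Hausdorff dimension zero, and let $u$ be any trigonometric polynomial. For all $N,k\in\mathbb N$ and all small enough $\varepsilon$, the patch initially bounded by $w+\varepsilon u$ stays $O(\varepsilon)$-close in $C^k$ to the ellipse, up to rigid motions, for $|t|\le\varepsilon^{-N}$.*

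This follows from Theorem 1.2 below. There are three difficulties:

- (i) the frequency of mode $2$ vanishes for every $\gamma$;
- (ii) the other frequencies are $n\Omega-\frac12+O(\kappa^{2n})$, so four-wave divisors are exponentially small in the wave numbers;
- (iii) the equation for the shape of the boundary is quasi-linear.

### 1.1 Contour dynamics equation

Let $z:\mathbb T\to\mathbb C$ be a positively oriented Jordan curve bounding a domain $D$. A parametrization of $\partial D(t)$ by fluid particles solves
$$\partial_t z=F(z),\qquad F(z)(\theta):=\frac{i}{2\pi}\int_D\frac{dA(\mathsf y)}{\overline{z(\theta)}-\overline{\mathsf y}} .\tag{1.2}$$
Conversely, a smooth solution of (1.2) bounds the Yudovich solution [MB, Chapter 8]. For $\sigma>0$ we work in the Banach algebra
$$\mathcal X_\sigma:=\Big\{u=\sum_{n\in\mathbb Z}u_ne^{in\theta}\ :\ \|u\|_\sigma:=\sum_n|u_n|e^{\sigma|n|}<\infty\Big\}.$$
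Since $\operatorname{Im}(\bar ww')=1$, each $u\in\mathcal X_\sigma$ splits into a radial and a tangential part,
$$u=q\,w+a\,w',\qquad q=\operatorname{Im}(\bar u w'),\quad a=\operatorname{Im}(\bar wu),\tag{1.3}$$
with real $q,a\in\mathcal X_\sigma$. Set $\mu_n^\pm:=n\Omega-\frac12\pm\frac12\kappa^n$. These numbers are positive for $n\ge3$ and $\gamma<3$, because $\mu_3^-=\frac14(1+\kappa)^2(1-2\kappa)$ and $\mu_n^-$ increases with $n$. The frequencies and the complex amplitudes of Love's modes on the curve $Z=w+u$ are, for $n\ge 3$,
$$\Omega_n:=(\mu_n^+\mu_n^-)^{\frac12},\qquad x_n(Z):=S_n^{-1}\operatorname{Re}q_n+iS_n\operatorname{Im}q_n,\qquad S_n:=(\mu_n^+/\mu_n^-)^{\frac14}.\tag{1.4}$$

### 1.2 Main result: stability for times $\varepsilon^{-N}$

**Theorem 1.2 (Almost global stability).** *There is a set $\mathcal E\subset(1,3)$ of Hausdorff dimension zero with the following property. For every $\gamma\in(1,3)\setminus\mathcal E$ and $N\in\mathbb N$ there is $K>0$, and for every $\sigma>0$ there are $\varepsilon_0,C>0$, such that the following holds. Let $\partial D(0)=z_0(\mathbb T)$ with*
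$$\|z_0-w\|_{\sigma+K}\le\varepsilon\le\varepsilon_0 ,$$
*and let $\mathsf c$ and $\pi\varrho^2$ be the center of mass and the area of $D(0)$. Then $|\mathsf c|+|\varrho-1|\le C\varepsilon$ and, for all $|t|\le\varepsilon^{-N}$:*

1. *the boundary $\partial D(t)$ has a parametrization by fluid particles of the form*
$$\theta\mapsto\mathsf c+\varrho\, e^{i\varphi(t)}Z\big(t,\theta+\chi(t)\big),\qquad \|Z(t)-w\|_\sigma\le C\varepsilon,\qquad|\dot\varphi-\Omega|+|\dot\chi-\Omega|\le C\varepsilon ;$$
2. *the amplitudes of Love's modes are almost conserved:*
$$\sum_{n\ge3}e^{\sigma n}\,\Big|\,|x_n(Z(t))|-|x_n(Z(0))|\,\Big|\le C\varepsilon^{3/2}.$$

We add some comments.

1. **No filamentation.** On this time scale the curvature and the length of $\partial D(t)$ stay $O(\varepsilon)$-close to those of the ellipse. No material arc is stretched by more than a factor $\gamma+O(\varepsilon)$.

2. **The initial data.** They fill a whole ball of a Banach space. No symmetry is assumed, no Cantor set of amplitudes is excluded, and the area and angular momentum need not be those of the ellipse. An entire profile is admissible for all $N$ at once, which gives Theorem 1.1.

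3. **Regularity.** The extra width $K$ depends on $N$, as the Sobolev index does in the usual almost global existence theorems. We make no claim for perturbations of finite smoothness. In view of (ii) we do not expect the same time scale for them.

4. **Beyond Love's threshold.** If $z_0(\theta+\pi)=-z_0(\theta)$, then $q$ and $a$ have only even modes. The proof, with all wave numbers restricted to even integers, then applies whenever $\mu_4^->0$. This means $\kappa^2<\sqrt2-1$, that is $\gamma<4.61\ldots$

*Related literature.* For the disk and for flat interfaces, all linear waves have the same frequency in the frame of the boundary particles. The dynamics on the time scale $\varepsilon^{-2}$ is then described by a resonant cubic equation [D, BH], and computations indicate that the boundary filaments on that scale [D, DCG]. Lifespans of order $\varepsilon^{-2}$ are known for vorticity fronts [HMSZ], for the Burgers–Hilbert model [HI], and for generalized SQG patches near the disk [BCGS, MMS]. Extended lifespans near small traveling waves of the Burgers–Hilbert equation are proved in [CCZ]. Theorem 1.2 shows that an arbitrarily small eccentricity, outside $\mathcal E$, removes the time scale $\varepsilon^{-2}$ for the data considered here.

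### 1.3 Ideas of proof and plan of the paper

**The reduction of the angular momentum.** For (i) we use the key idea of [BHM]. The angular momentum has a nonzero differential at the ellipse, so it can replace one real component of mode $2$ as a coordinate. The other component is replaced by the time that the flow of the angular momentum needs to reach a transversal section, and this variable drops out of the equation. We apply the idea to the rotations of the plane and, at the same time, to the shifts of the particle labels.

**Wide strips.** The conformal map of the exterior of the ellipse degenerates at the foci, which suggests a limit on the width of the strips one can use. We show that there is no such limit: $F$ is analytic on $\mathcal X_\sigma$ for *every* $\sigma$. This deals with (iii), since no derivative is lost. It is also the answer to (ii). We normalize the interactions among modes $n\le L$, with $L$ a small multiple of $|\log\varepsilon|$, at the cost of a factor $\varepsilon^{-1/2}$. In a wide strip the remaining modes are smaller than any prescribed power of $\varepsilon$.

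**The labels.** The price of the Lagrangian description is an infinite family of tangential modes, with the completely resonant frequencies $k\Omega$. We choose the initial labels so that, in normal form coordinates, these modes are as small as the high ones. Their mutual resonances are then harmless.

Several tools are borrowed. The splitting into low and high modes goes back to [B, BG], and its use with analytic norms to [FG]. Reversibility replaces the Hamiltonian structure as in [BD]. A zero mode is removed by symmetry in [FGL]. The Taylor expansion of the frequencies in $\kappa^2$ comes from [BHM], and the view of (1.2) as an ordinary differential equation from [MB].

Section 2 treats the analyticity and the symmetries of $F$. Sections 3 and 4 study the linear frequencies. Section 5 performs the reduction, Section 6 the normal form, and Section 7 concludes the proof.

**Notation.** "Analytic" means real-analytic. Such maps extend holomorphically to complex balls, on which a variable and its conjugate are independent. The constants $c,C$ may depend on $\gamma$, $\sigma$ and the order of the normal form, but never on $\varepsilon$ or $L$.

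## 2. Analyticity and symmetries

### 2.1 The vector field on wide strips

**Proposition 2.1 (Analyticity).** *For every $\sigma>0$, the map $F$ is analytic from a neighborhood of $w$ in $\mathcal X_\sigma$ to $\mathcal X_\sigma$. Moreover $F(w)=\Omega(iw+w')$.*

*Proof.* Put $\rho=e^\sigma$ and regard $z\in\mathcal X_\sigma$ as a Laurent series in $\zeta=e^{i\theta}$. Let $z^*(\zeta):=\sum\bar z_n\zeta^{-n}$. Fix $\rho_1$ with $\max\{1,\kappa\rho\}<\rho_1<\rho$. For $1\le|\eta|\le\rho_1$ define
$$(\Delta_\eta f)(\zeta):=\frac{f(\zeta)-f(\eta)}{\zeta-\eta}.$$
Summing geometric series gives, for $n\geq1$,
$$\|\Delta_\eta\zeta^n\|_\sigma\le\frac{\rho^n}{\rho-\rho_1},\qquad\|\Delta_\eta\zeta^{-n}\|_\sigma\le\frac{\rho^{n+1}}{\rho-1}.$$
So $\Delta_\eta$ is bounded on $\mathcal X_\sigma$, uniformly in $\eta$. Also $\Delta_\eta w=r\big(1-\kappa/(\zeta\eta)\big)$. Hence, for $z$ close to $w$:

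- $\Delta_\eta z(\zeta)\ne0$ for $|\zeta|=1$ and $1\le|\eta|\le\rho_1$. In particular $z$ is a regular Jordan curve.
- For $|\eta|=\rho_1$, the function $\Delta_\eta z$ is invertible in $\mathcal X_\sigma$, because $\|\kappa/(\zeta\eta)\|_\sigma=\kappa\rho/\rho_1<1$.

For $\mathsf x\in D$, the Cauchy–Pompeiu formula gives
$$\frac1\pi\int_D\frac{dA(\mathsf y)}{\mathsf x-\mathsf y}=\frac1{2\pi i}\oint_{\partial D}\frac{\bar{\mathsf x}-\bar{\mathsf y}}{\mathsf y-\mathsf x}\,d\mathsf y .$$
By continuity this holds on $\partial D$ as well. Therefore, for $|\zeta|=1$,
$$\overline{F(z)}=\frac1{4\pi}\oint_{|\eta|=1}\frac{\Delta_\eta z^*}{\Delta_\eta z}\,dz(\eta)=\frac1{4\pi}\oint_{|\eta|=\rho_1}\frac{\Delta_\eta z^*}{\Delta_\eta z}\,dz(\eta).$$
The first property above allows the change of contour. By the second, the last integrand is an analytic function of $z$ with values in $\mathcal X_\sigma$, uniformly in $\eta$. This proves analyticity.

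For $z=w$ the residue at infinity gives $F(w)=2i\Omega r\zeta=\Omega(iw+w')$. ∎

### 2.2 Prime integrals and reversible structure

The area, first moment and angular momentum of $D$ are prime integrals. They are bounded polynomials on $\mathcal X_\sigma$:
$$\mathcal A=\tfrac12\int_{\mathbb T}\operatorname{Im}(\bar zz'),\qquad\mathcal C=\tfrac13\int_{\mathbb T}z\operatorname{Im}(\bar zz'),\qquad J=\tfrac14\int_{\mathbb T}|z|^2\operatorname{Im}(\bar zz').$$
In the notation (1.3), their differentials at $w$ are $\int q$, $\int qw$ and $\int q|w|^2$. Thus
$$d\mathcal A\,u=2\pi q_0,\qquad d\mathcal C\,u=2\pi r(\bar q_1+\kappa q_1),\qquad dJ\,u=2\pi r^2\big((1+\kappa^2)q_0+2\kappa\operatorname{Re}q_2\big).\tag{2.1}$$

The dynamics commutes with translations and dilations of the plane. Let $g$ be an orientation-preserving diffeomorphism of $\mathbb T$ and let $(\mathcal Sz)(\theta):=\overline{z(-\theta)}$. Directly from (1.2),
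$$F(e^{i\varphi}z\circ g)=e^{i\varphi}F(z)\circ g,\qquad F\circ\mathcal S=-\mathcal S\circ F.\tag{2.2}$$
The involution $\mathcal S$ fixes $w$ and acts on (1.3) by $q_n\mapsto\bar q_n$, $a_n\mapsto-\bar a_n$.

## 3. Linearized vector field at the ellipse

The curve $w$ is a zero of $Y(z):=F(z)-\Omega(iz+z')$. Let $\mathcal L:=dY(w)$. The first statement below is Love's computation, in the form given in [BHM].

**Lemma 3.1 (Linearized system).** *Along $\dot u=\mathcal Lu$ one has $\dot x_n=-i\Omega_nx_n$ for all $n\ge3$. Moreover $\mathcal L(aw')=-\Omega a'w'$ for every real function $a$.*

*Proof.* If $\psi$ is the stream function of the patch bounded by $z$, then
$$\operatorname{Im}\big(\overline{Y(z)}z'\big)=-\partial_\theta\big[\psi(z)-\tfrac\Omega2|z|^2\big].$$
On the ellipse, $\nabla\psi(w)-\Omega w=-i\Omega w'$ by Proposition 2.1. Linearizing, we obtain
$$\dot q=-\partial_\theta\Big[\Omega q+\frac1{2\pi}\int_{\mathbb T}\log|w(\theta)-w(\theta')|\,q(\theta')\,d\theta'\Big].$$
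Now $|w(\theta)-w(\theta')|=r\,|1-e^{i(\theta'-\theta)}|\,|1-\kappa e^{-i(\theta+\theta')}|$. Expanding the logarithm gives, for $n\ge1$,
$$\dot q_n=-in\Omega q_n+\tfrac i2(q_n+\kappa^n\bar q_n).$$
Equivalently $\operatorname{Re}\dot q_n=\mu_n^+\operatorname{Im}q_n$ and $\operatorname{Im}\dot q_n=-\mu_n^-\operatorname{Re}q_n$. By (1.4) this is the first claim.

Differentiating (2.2) with respect to $g$ gives $dF(w)[aw']=a\,(F(w))'=\Omega a(iw'+w'')$. The second claim follows. ∎

From (1.4) we also have
$$\Omega_n=n\Omega-\tfrac12+O(\kappa^{2n}),\qquad S_n=1+O(\kappa^n).\tag{3.1}$$

## 4. Non-resonance properties of the linear frequencies

We use the index set $\mathtt I=\{0\}\sqcup\mathtt P\sqcup\mathtt T$. The set $\mathtt P$ of shape modes is a copy of $\{3,4,\dots\}$, and the set $\mathtt T$ of tangential modes is a copy of $\{1,2,\dots\}$. We write $\langle m\rangle$ for the integer attached to $m\in\mathtt I$, and we put
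$$\lambda_0:=0,\qquad\lambda_m:=\Omega_{\langle m\rangle}\quad(m\in\mathtt P),\qquad\lambda_m:=\langle m\rangle\Omega\quad(m\in\mathtt T).$$
We need to bound the divisors
$$\delta=\lambda_m-s\lambda_{m'}-\sum_{n=3}^L\ell_n\Omega_n,\qquad m,m'\in\mathtt I,\quad s=\pm1,\quad\ell_n\in\mathbb Z,\quad\sum|\ell_n|\le M.\tag{4.1}$$
Collecting terms, $\delta=b\,\Omega+\sum_{n\ge3}c_n\Omega_n$, where $b$ comes only from tangential indices. We call $\delta$ *trivial* if the integers $b$ and $c_n$ all vanish.

**Proposition 4.1 (Small divisors).** *There is a set $\mathcal E\subset(1,3)$ of Hausdorff dimension zero such that, for $\gamma\notin\mathcal E$ and $M\in\mathbb N$, there is $\tau=\tau(\gamma,M)\geq 1$ with the following property. For all $L\ge3$, every nontrivial divisor (4.1) satisfies $|\delta|\ge e^{-\tau L}$.*

The bound is uniform in $m$ and $m'$. We use the Turán–Nazarov inequality [N, Theorem I]. It states that if $f(x)=\sum_{k=1}^Tf_ke^{\beta_kx}$, $I$ is an interval and $E\subset I$ has positive measure, then
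$$\sup_I|f|\le e^{|I|\max_k|\operatorname{Re}\beta_k|}\Big(\frac{C_*|I|}{|E|}\Big)^{T-1}\sup_E|f|,\tag{4.2}$$
where $C_*$ is an absolute constant.

**Lemma 4.2 (Bounded wave numbers).** *For $\gamma$ outside a set $\mathcal E$ of Hausdorff dimension zero and for $M\in\mathbb N$, there is $\tau_0$ such that*
$$\Big|\tfrac12b_0+b_1\Omega+\sum_{n=3}^Hc_n\Omega_n\Big|\ge e^{-\tau_0H}$$
*for all $H\ge3$ and all integers $b_0,b_1,c_n$, not all zero, with $|b_0|,|b_1|\le H$ and $\sum|c_n|\le M$.*

*Proof.* Let $\xi:=\kappa^2\in(0,\frac14)$. Then $4\Omega=1-\xi$ and $4\Omega_n=\sqrt{g_n(\xi)}$, where $g_n(\xi):=(n-2-n\xi)^2-4\xi^n$. Let $n_1<\dots<n_k$, $k\le M$, be the indices with $c_n\neq0$. Consider the product over all choices of signs
$$P(\xi):=\prod_\pm\Big(2b_0+b_1(1-\xi)+\sum_{j=1}^k\pm c_{n_j}\sqrt{g_{n_j}(\xi)}\Big).$$
It is a polynomial in $\xi,\xi^{n_1},\dots,\xi^{n_k}$ with integer coefficients and total degree at most $2^k$. So $P\in\mathbb Z[\xi]$ has degree at most $2^MH$ and at most $T$ monomials, where $T$ depends only on $M$.

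The polynomial $P$ is not zero. This is clear if $k=0$. Otherwise use the expansion
$$\sqrt{g_n(\xi)}=n-2-n\xi-\frac{2\xi^n}{n-2}+O(\xi^{n+1}),$$
which shows that the coefficient of $\xi^{n_1}$ in each factor is nonzero.

Fix a compact interval $I\subset(0,\frac14)$. The leading coefficient of $P$ is a nonzero integer, so Chebyshev's inequality for polynomials gives $\sup_I|P|\ge(|I|/4)^{\deg P}$. Apply (4.2) with $\xi=e^x$. If $\tau_1=\tau_1(M,I)$ is large enough, the set
$$\{\xi\in I:\ |P(\xi)|\le e^{-\tau_1H}\}$$
has measure at most $Ce^{-H}$. It is a union of at most $2^MH$ intervals.

For each $H$ there are at most $CH^{M+2}$ polynomials $P$, and $\sum_HH^{M+3}e^{-\beta H}<\infty$ for every $\beta>0$. Hence the points which belong to such sets for infinitely many $H$ form a set of Hausdorff dimension zero. Remove these points and the algebraic numbers. At each remaining $\xi\in I$ there is $\tau_1'$ such that $|P(\xi)|\ge e^{-\tau_1'H}$ for all $H$ and $P$.

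Each factor of $P$ is at most $CH$ in modulus, and one of them is four times the quantity to be estimated. This gives the bound. Finally take a countable union over $M$ and $I$, and note that $\gamma\mapsto\xi$ is a diffeomorphism. ∎

*Proof of Proposition 4.1.* Let $\delta$ be nontrivial. We may assume $|\delta|\le1$. We have $\sum|c_n|\le M+2$, and $c_n\ne0$ for at most two indices $n>L$.

For $H\ge L$, replace each $\Omega_n$ with $n>H$ by $n\Omega-\frac12$. This gives
$$\delta_H=\tfrac12b_0+b_1\Omega+\sum_{n\le H}c_n\Omega_n,\qquad b_0=-\sum_{n>H}c_n,\quad b_1=b+\sum_{n>H}nc_n .$$
The coefficients of $\delta_H$ are not all zero. To see this, count the indices $n>H$ with $c_n\ne0$.

- If there is none, then $\delta_H=\delta$, which is nontrivial.
- If there is one, then $b_0\ne0$.
- If there are two, $n\ne n'$, then $m,m'\in\mathtt P$. So $b=0$ and $|c_n|=|c_{n'}|=1$. Either $b_0\neq0$, or $b_1=\pm(n-n')\ne0$.

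By (3.1) we have $|\delta_H|\le C$, and so $|b_1|\le CH$. Lemma 4.2, with $M+2$ and $CH$ in place of $M$ and $H$, gives $|\delta_H|\ge e^{-\tau_2H}$ for some $\tau_2=\tau_2(\gamma,M)$.

Let $k_0\ge2$ be an integer. One of the three intervals $(H,k_0H]$, with $H\in\{L,k_0L,k_0^2L\}$, contains no $n$ with $c_n\ne0$. For this $H$, (3.1) gives $|\delta-\delta_H|\le C\kappa^{2k_0H}$. If $k_0=k_0(\gamma,M)$ is large, this is at most $\frac12e^{-\tau_2H}$. Hence $|\delta|\ge\frac12e^{-\tau_2k_0^2L}$. ∎

From now on $\gamma\in(1,3)\setminus\mathcal E$ is fixed.

## 5. The reduction of the angular momentum

### 5.1 The section

In the notation (1.3), define $\mathfrak s(u):=(\operatorname{Im}q_2,\,a_0)\in\mathbb R^2$. The rotations and the shifts of the labels are generated at $w$ by
$$iw=(2r^2\kappa\sin2\theta)\,w+|w|^2w'\qquad\text{and}\qquad w'.\tag{5.1}$$
Thus $\mathfrak s(iw)=\big(-r^2\kappa,\ r^2(1+\kappa^2)\big)$ and $\mathfrak s(w')=(0,1)$. These vectors are independent because $\kappa\ne0$.

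The map $Z\mapsto\mathfrak s(Z')$ involves only finitely many Fourier coefficients. So, for $Z$ near $w$, there are unique real numbers $\varpi(Z)$ and $\nu(Z)$, analytic in $Z$, such that
$$\mathcal F(Z):=F(Z)-\varpi(Z)\,iZ-\nu(Z)\,Z'\qquad\text{satisfies}\qquad\mathfrak s(\mathcal F(Z))=0 .$$
We have $\varpi(w)=\nu(w)=\Omega$ and $\mathcal F(w)=0$. By (2.2) and $\mathfrak s\circ\mathcal S=-\mathfrak s$, the functions $\varpi$ and $\nu$ are $\mathcal S$-invariant, and $\mathcal F\circ\mathcal S=-\mathcal S\circ\mathcal F$.

**Lemma 5.1 (Reduced equation).** *Let $z(t)$ solve (1.2), with $z(0)$ close to $w$ in $\mathcal X_\sigma$ and $\mathfrak s(z(0)-w)=0$. Define*
$$Z(t,\theta):=e^{-i\varphi(t)}z\big(t,\theta-\chi(t)\big),\qquad\dot\varphi=\varpi(Z),\quad\dot\chi=\nu(Z),\quad\varphi(0)=\chi(0)=0 .$$
*Then $z$, $\varphi$ and $\chi$ exist as long as $Z(t)$ stays in a fixed small ball of $\mathcal X_\sigma$ centered at $w$. The curve $Z$ is continuous in $\mathcal X_\sigma$ and $C^1$ in $\mathcal X_{\sigma/2}$. It satisfies $\dot Z=\mathcal F(Z)$ and $\mathfrak s(Z-w)=0$.*

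*Proof.* Rotations and shifts are isometries of $\mathcal X_\sigma$ which commute with $F$. By Proposition 2.1, $F$ is therefore bounded and Lipschitz on a uniform neighborhood of the orbit of $w$. So Picard's theorem applies to (1.2) there.

For $z\in\mathcal X_\sigma$, the map $(\varphi,\chi)\mapsto e^{-i\varphi}z(\cdot-\chi)$ is smooth with values in $\mathcal X_{\sigma/2}$. So Picard's theorem also applies to the equations for $\varphi$ and $\chi$. Differentiating the definition of $Z$ and using (2.2) gives $\dot Z=\mathcal F(Z)$. Hence $\mathfrak s(Z-w)$ is constant. ∎

### 5.2 The angular momentum as a coordinate

Let $\mathcal Y_\sigma$ be the space of sequences $x=(x_m)_{m\in\mathtt I}$, with $x_0\in\mathbb R$ and $x_m\in\mathbb C$ otherwise, normed by
$$\|x\|_\sigma:=\sum_m|x_m|e^{\sigma\langle m\rangle}.$$
Put $(\Lambda x)_m:=\langle m\rangle x_m$ and $(Ax)_m:=-i\lambda_mx_m$. By (3.1), the operator $A+i\Omega\Lambda$ is bounded.

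To a curve $Z=w+qw+aw'$ we attach the sequence $x(Z)$ defined by
$$x_0:=J(Z)-J(w),\qquad x_m:=x_{\langle m\rangle}(Z)\quad(m\in\mathtt P),\qquad x_m:=i\,a_{\langle m\rangle}\quad(m\in\mathtt T).\tag{5.2}$$
Consider the set
$$\mathfrak M:=\{Z:\ \mathfrak s(Z-w)=0,\ \mathcal A(Z)=\pi,\ \mathcal C(Z)=0\}.$$
By (2.1), the differential of $(\mathcal A,\mathcal C,J)$ with respect to $(q_0,q_1,\operatorname{Re}q_2)$ is invertible. The implicit function theorem shows that (5.2) is an analytic chart of $\mathfrak M$ near $w$, for every $\sigma$. In this chart $\mathcal S$ is complex conjugation. By the conservation laws, the curve of Lemma 5.1 stays in $\mathfrak M$ if it starts there, and $x_0$ is constant along it.

**Proposition 5.2 (Reduced system).** *In the chart (5.2) the reduced equation is*
$$\dot x=V(x):=-i\nu(x)\Lambda x+G(x).\tag{5.3}$$
*For every $\sigma>0$, the maps $\nu:\mathcal Y_\sigma\to\mathbb R$ and $G:\mathcal Y_\sigma\to\mathcal Y_\sigma$ are analytic near $0$. They satisfy*
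$$\nu(0)=\Omega,\quad G(0)=0,\quad G_0\equiv0,\qquad\nu(\bar x)=\nu(x),\quad G(\bar x)=-\overline{G(x)}.\tag{5.4}$$
*Moreover $dV(0)=A+B$. The operator $B$ is bounded, depends only on the components in $\{0\}\cup\mathtt P$, and has nonzero components only in $\mathtt T$.*

*Proof.* Since $w''=-w$, we have $Z'=(q'-a)w+(1+q+a')w'$. By Proposition 2.1, the only unbounded terms in the equations for $q_n$ and $a_n$ are therefore $-i\nu nq_n$ and $-i\nu na_n$. The change from $q_n$ to $x_n$ produces only bounded terms, because $n(S_n-1)$ is bounded by (3.1). This proves (5.3). The symmetry of $\mathcal F$ and the conservation of $J$ give (5.4).

Next,
$$d\mathcal F(w)u=\mathcal Lu-(d\varpi\,u)\,iw-(d\nu\,u)\,w'.$$
By (5.1), the last two terms do not contribute to $q_n$ for $n\ge3$. So Lemma 3.1 gives the components of $dV(0)$ in $\mathtt P$.

By (2.1), a tangent vector whose coordinates are supported in $\mathtt T$ has the form $u=aw'$ with $a_0=0$. For such a vector, $\mathcal Lu=-\Omega a'w'$ is annihilated by $\mathfrak s$. Hence $d\varpi\,u=d\nu\,u=0$, and $dV(0)$ acts on it as $A$. Finally, $B=dG(0)-(A+i\Omega\Lambda)$ is bounded. ∎

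The only coordinate with zero frequency is now the constant $x_0$.

## 6. Birkhoff normal form

Write $x_m^+:=x_m$ and $x_m^-:=\bar x_m$, using only the sign $+$ for $m=0$. For $\alpha=((m_1,s_1),\dots,(m_d,s_d))$ put
$$x^\alpha:=\prod_jx_{m_j}^{s_j},\qquad\lambda(\alpha):=\sum_js_j\lambda_{m_j},\qquad n(\alpha):=\sum_js_j\langle m_j\rangle,\qquad\delta_{m,\alpha}:=\lambda_m-\lambda(\alpha).$$
A homogeneous polynomial map of degree $d$ has the form $P_m(x)=\sum_\alpha P_{m,\alpha}x^\alpha$, with coefficients symmetric in $\alpha$. We set
$$|P|_\sigma:=\sup_\alpha\ e^{-\sigma\sum_j\langle m_j\rangle}\sum_m|P_{m,\alpha}|\,e^{\sigma\langle m\rangle}.$$
Since $\mathcal Y_\sigma$ is a weighted $\ell^1$ space, $|P|_\sigma$ is the norm of the associated multilinear map. Up to a constant depending on $d$, it is therefore equivalent to the supremum of $\|P\|_\sigma$ on the complex unit ball.

The Taylor coefficients of $G$ do not depend on $\sigma$. By (5.4) they are purely imaginary. We denote by $G^{(d)}$ the part of degree $d$ of $G$.

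**Lemma 6.1 (Conjugation step).** *Let $V$ satisfy (5.3)–(5.4) and let $\Theta\ge1$. Let $\mathcal D$ be a symmetric set of pairs $(m,\alpha)$ of degree $d$, with $m\ne0$ and $|\delta_{m,\alpha}|\ge\Theta^{-1}$. Let $G^{\mathcal D}$ be the corresponding part of $G^{(d)}$. Define*
$$f_{m,\alpha}:=\frac{G_{m,\alpha}}{i\delta_{m,\alpha}}\ \text{ on }\mathcal D,\qquad f_{m,\alpha}:=0\ \text{ elsewhere},\qquad\mathcal Kf(x):=df(x)[i\Lambda x]-i\Lambda f(x).$$
*Then*
$$Af-df[Ax]=-G^{\mathcal D},\qquad|f|_\sigma+|\mathcal Kf|_\sigma\le C\,\Theta\,|G^{(d)}|_\sigma .\tag{6.1}$$
*Where $\mathrm{Id}+df$ is invertible, the map $\Psi:=\mathrm{Id}+f$ pulls $V$ back to $-i(\nu\circ\Psi)\Lambda x+G^+$. This field again satisfies (5.4), and*
$$(\mathrm{Id}+df)\,G^+=G\circ\Psi+(\nu\circ\Psi)\,\mathcal Kf .\tag{6.2}$$

*Proof.* The coefficients of $Af-df[Ax]$ are $-i\delta_{m,\alpha}f_{m,\alpha}$, which gives the identity in (6.1). Those of $\mathcal Kf$ are $-i(\langle m\rangle-n(\alpha))f_{m,\alpha}$. Since $\lambda_m-\Omega\langle m\rangle$ is bounded,
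$$\Omega\,|\langle m\rangle-n(\alpha)|\le|\delta_{m,\alpha}|+C .$$
This gives the estimate in (6.1).

Because $\nu$ is a real scalar,
$$V\circ\Psi=(\mathrm{Id}+df)\big[-i(\nu\circ\Psi)\Lambda x\big]+(\nu\circ\Psi)\mathcal Kf+G\circ\Psi ,$$
which is (6.2). The coefficients of $f$ are real and $f_0=0$, so (5.4) is preserved. ∎

The unbounded term is never normalized. It only rotates the phases of the $x_m$.

**The linear step.** Apply Lemma 6.1 with $d=1$ and $G^{\mathcal D}=B$. The divisors are $k\Omega\pm\Omega_n$ and $k\Omega$, with $k\ge1$. They are nontrivial, so they are bounded below by Proposition 4.1 with $L=3$.

The resulting $f$ has the same triangular form as $B$. Hence $f^2=fB=Bf=fAf=0$, and
$$(\mathrm{Id}+f)^{-1}(A+B)(\mathrm{Id}+f)=A+B+Af-fA=A .$$
We denote the new coordinates by $\hat x(Z)$. They differ from (5.2) only in the components in $\mathtt T$, by a bounded linear function of the other components. In these coordinates
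$$G=G^{(1)}+Q,\qquad G^{(1)}=A+i\Omega\Lambda,\qquad Q=O(\|x\|_\sigma^2).$$

**The nonlinear steps.** Fix $M\ge2$ and $L\ge3$, and put $\Theta:=e^{\tau L}$ with $\tau=\tau(\gamma,M)$. We call *low* the index $0$ and the indices $m\in\mathtt P$ with $\langle m\rangle\le L$. All other indices, including all of $\mathtt T$, are called *normal*. We write $y$ for the normal part of $x$.

**Proposition 6.2 (Normal form).** *There is a polynomial map $\Phi$ with the following properties, for every $\sigma>0$. The maps $\Phi^{\pm1}$ are analytic on the ball $\|x\|_\sigma\le c/\Theta$, and there*
$$\|\Phi^{\pm1}(x)-x\|_\sigma\le C\Theta\|x\|_\sigma^2 .\tag{6.3}$$
*In the coordinates $x=\Phi^{-1}(\hat x)$ the reduced equation is*
$$\dot x_m=i\,h_m(x)\,x_m+R_m(x),\qquad h_m(x)\in\mathbb R .\tag{6.4}$$
*The low and normal parts of the remainder satisfy*
$$\begin{aligned}\|R^{\rm low}\|_\sigma&\le C\|x\|_\sigma\|y\|_\sigma+C\Theta^{M-1}\|x\|_\sigma^{M+1},\\ \|R^{\rm nor}\|_\sigma&\le C\|y\|_\sigma^2+C\Theta^{M-1}\|x\|_\sigma^{M+1}.\end{aligned}\tag{6.5}$$

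*Proof.* Call a pair $(m,\alpha)$ with $m\ne0$ *relevant* in the following two cases:

- (a) $\alpha$ contains no normal index;
- (b) $\alpha$ contains exactly one normal index, and $m$ is normal.

In degree at most $M$, the divisor of a relevant pair has the form (4.1), with $m'=0$ in case (a).

**Step 1: the iteration.** For $d=2,\dots,M$ in turn, we apply Lemma 6.1 to the relevant pairs of degree $d$ with nontrivial divisor. Proposition 4.1 provides the bound $|\delta_{m,\alpha}|\geq\Theta^{-1}$. We claim that at each stage, on a complex ball of radius $c/\Theta$,
$$|\nu-\Omega|\le C\|x\|_\sigma,\qquad\|Q\|_\sigma\le C\|x\|_\sigma^2 .\tag{6.6}$$
The constants may change at each of the finitely many steps.

The bounds hold at the start. Assume that they hold before step $d$. Cauchy's estimates give $|Q^{(d)}|_\sigma\le C\Theta^{d-2}$. By (6.1), on a smaller ball of radius $c/\Theta$,
$$\|G^{\mathcal D}\|_\sigma\le C\|x\|_\sigma^2,\qquad\|f\|_\sigma+\|\mathcal Kf\|_\sigma\le C\Theta\|x\|_\sigma^2,\qquad\|df\|\le\tfrac12 .$$
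We have $G^{(1)}f-df[G^{(1)}x]+\Omega\mathcal Kf=Af-df[Ax]=-G^{\mathcal D}$. So (6.2) becomes
$$(\mathrm{Id}+df)\,Q^+=Q\circ\Psi+(\nu\circ\Psi-\Omega)\,\mathcal Kf-G^{\mathcal D}.$$
Each term on the right is $O(\|x\|_\sigma^2)$ on that ball, so (6.6) persists. The same formula shows that the terms of degree less than $d$ are unchanged and that $G^{\mathcal D}$ is removed.

Let $\Phi$ be the composition of the $M-1$ maps $\Psi$. The bounds on $f$ and $df$ give (6.3).

**Step 2: the resonant terms.** Consider a relevant pair with trivial divisor. In case (a), $m$ must be low. In case (b), the normal factor of $x^\alpha$ must be $x_m$ itself. In both cases
$$x^\alpha=x_m\,x_0^{\,p_0}\prod_{n=3}^L|x_n|^{2p_n}$$
for some integers $p_n\ge0$. The coefficient is purely imaginary, so this term has the form $i\cdot(\text{real})\cdot x_m$. The terms $-i\nu\Lambda x$ and $G^{(1)}x$ have the same form. Together they make up the first term of (6.4).

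**Step 3: the remainder.** The other monomials of degree $d\le M$ are not relevant. They contain at least one normal factor if $m$ is low, and at least two if $m$ is normal. Since $|Q^{(d)}|_\sigma\le C\Theta^{d-2}$ and $\Theta\|x\|_\sigma\le c$, they are bounded by the first terms in (6.5).

By (6.6) and Cauchy's estimates, the terms of degree greater than $M$ are bounded by $C\|x\|_\sigma^2(\Theta\|x\|_\sigma)^{M-1}$ on half of the ball. This completes the proof. ∎

## 7. Proof of Theorem 1.2

Given $N$ and $\sigma$, set
$$M:=4N+3,\qquad K:=2\tau(N+2)+1,\qquad\sigma_1:=\sigma+K-1,\qquad L:=\Big\lfloor\frac{|\log\varepsilon|}{2\tau}\Big\rfloor ,$$
with $\tau=\tau(\gamma,M)$. Note that $K$ does not depend on $\sigma$. For small $\varepsilon$ we have $L\geq 3$ and
$$\Theta\le\varepsilon^{-1/2},\qquad e^{-(\sigma_1-\sigma)L}\le C\varepsilon^{N+2}.\tag{7.1}$$
We use Proposition 6.2 with the widths $\sigma/2$, $\sigma$ and $\sigma_1$. All the points considered below have size $O(\varepsilon)$, which is much smaller than $1/\Theta$. So the inverses of $\Phi$ at these three widths agree on them.

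The bound $|\mathsf c|+|\varrho-1|\le C\varepsilon$ follows from Section 2.2. Replacing $z_0$ by $(z_0-\mathsf c)/\varrho$, we may assume that
$$\mathcal A(z_0)=\pi,\qquad\mathcal C(z_0)=0,\qquad\|z_0-w\|_{\sigma_1+1}\le C\varepsilon .$$

### 7.1 Choice of the labels

**Lemma 7.1 (Initial datum).** *There are $\phi\in\mathbb R$ and a real trigonometric polynomial $p$ of degree at most $L$, with $|\phi|+\|p\|_{\sigma_1}\le C\varepsilon$, such that*
$$Z_0:=e^{-i\phi}z_0\circ(\mathrm{Id}+p)\in\mathfrak M$$
*and the sequence $x(0):=\Phi^{-1}(\hat x(Z_0))$ satisfies*
$$\|x(0)\|_\sigma\le C_1\varepsilon,\qquad\|y(0)\|_\sigma\le C\varepsilon^{N+3}.$$

*Proof.* Let $|\phi|+\|p\|_{\sigma_1}\le C_0\varepsilon$, with $C_0$ to be chosen. Then $\mathrm{Id}+p$ is a diffeomorphism of $\mathbb T$, so the curve $Z_0$ has $\mathcal A=\pi$ and $\mathcal C=0$.

For any $g\in\mathcal X_{\sigma_1+1}$ we have $\|\partial_\theta^kg\|_{\sigma_1}\le k!\,\|g\|_{\sigma_1+1}$. Taylor's series in the algebra $\mathcal X_{\sigma_1}$ therefore gives
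$$Z_0=w+(z_0-w)+u+O(\varepsilon^2),\qquad u:=-\phi\,iw+p\,w' .$$

The formulas defining $\hat x(Z)$ make sense for every $Z$ near $w$, on the section or not. So we can define the continuous map
$$\Xi(\phi,p):=\Big(\mathfrak s(Z_0-w),\ \big(\Phi^{-1}(\hat x(Z_0))_m\big)_{m\in\mathtt T,\ \langle m\rangle\le L}\Big)\in\mathbb R^2\times\mathbb C^L .$$
On the target we use the weights $e^{\sigma_1\langle m\rangle}$.

By (5.1), the vector $u$ has $q=-2r^2\kappa\phi\sin2\theta$ and $a=p-\phi|w|^2$. By (2.1), the components of $d\hat x(w)u$ in $\{0\}\cup\mathtt P$ vanish, so its components in $\mathtt T$ are the numbers $ia_k$. Hence the contribution of $u$ to $\Xi$ is
$$\mathcal T(\phi,p):=\big(r^2\kappa\phi,\ a_0,\ (ia_k)_{1\le k\le L}\big).$$
This linear map is an isomorphism, and its inverse is bounded uniformly in $L$. By (6.3) and (7.1),
$$\|\Xi(\phi,p)-\mathcal T(\phi,p)\|\le C_2\,\varepsilon+C(C_0)\,\varepsilon^{3/2},$$
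where $C_2$ does not depend on $C_0$.

Choose $C_0$ large and then $\varepsilon_0$ small. The map $-\mathcal T^{-1}(\Xi-\mathcal T)$ then sends the ball $|\phi|+\|p\|_{\sigma_1}\le C_0\varepsilon$ into itself. Brouwer's theorem gives a fixed point, which is a zero of $\Xi$.

For this choice $Z_0\in\mathfrak M$ and $\|x(0)\|_{\sigma_1}\le C_1\varepsilon$. Moreover $y(0)$ is supported on indices with $\langle m\rangle>L$. Therefore
$$\|y(0)\|_\sigma\le e^{-(\sigma_1-\sigma)L}\,C_1\varepsilon\le C\varepsilon^{N+3}$$
by (7.1). ∎

### 7.2 The bootstrap argument

The curve $Z_0$ bounds a rotated copy of $D(0)$. Let $Z(t)$ be the curve given by Lemma 5.1 with datum $Z_0$, and put $x(t):=\Phi^{-1}(\hat x(Z(t)))$. This function is continuous in $\mathcal Y_\sigma$ and $C^1$ in $\mathcal Y_{\sigma/2}$. By the chain rule in $\mathcal Y_{\sigma/2}$, it solves (6.4).

Since $h_m$ is real, $\frac d{dt}|x_m|^2=2\operatorname{Re}(\bar x_mR_m)$. Hence
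$$\big|\,|x_m(t)|-|x_m(0)|\,\big|\le\Big|\int_0^t|R_m(x(t'))|\,dt'\Big| .\tag{7.2}$$

Let $T_*\le\varepsilon^{-N}$ be the supremum of the times $T\le\varepsilon^{-N}$ such that the solution exists for $|t|\le T$ and satisfies
$$\|x(t)\|_\sigma\le2C_1\varepsilon,\qquad\|y(t)\|_\sigma\le\varepsilon^{N+2}.\tag{7.3}$$
By Lemma 7.1, $T_*>0$. For $|t|<T_*$, (7.1) gives
$$\Theta^{M-1}\|x\|_\sigma^{M+1}\le C\varepsilon^{(M+3)/2}=C\varepsilon^{2N+3}.$$
So (6.5) yields
$$\|R^{\rm nor}\|_\sigma\le C\varepsilon^{2N+3},\qquad\|R^{\rm low}\|_\sigma\le C\varepsilon^{N+3}.$$
Multiply (7.2) by $e^{\sigma\langle m\rangle}$ and sum, first over the normal indices and then over all indices. We obtain
$$\|y(t)\|_\sigma\le C\varepsilon^{N+3},\qquad\sum_{m\in\mathtt I}e^{\sigma\langle m\rangle}\,\big|\,|x_m(t)|-|x_m(0)|\,\big|\le C\varepsilon^3 .\tag{7.4}$$
For small $\varepsilon$ these bounds strictly improve (7.3). They also give $\|Z(t)-w\|_\sigma\le C\varepsilon$, so the solution can be continued by Lemma 5.1. Hence $T_*=\varepsilon^{-N}$.

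Item 1 of the theorem now follows from Lemma 5.1, after adding the constant $\phi$ to $\varphi$ and undoing the translation and the dilation. The bounds on $\dot\varphi$ and $\dot\chi$ hold because $\varpi(w)=\nu(w)=\Omega$.

For item 2, the components of $\hat x(Z)$ in $\mathtt P$ are the amplitudes (1.4). By (6.3) and (7.1),
$$\|\hat x(Z(t))-x(t)\|_\sigma\le C\varepsilon^{3/2}.$$
Together with (7.4) this proves item 2 and completes the proof of Theorem 1.2. ∎
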